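\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{condition}{Hypothesis}
\renewcommand{\thecondition}{\Alph{condition}}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The large deviations principle at speed $N^{d+1}$\\ for exclusion processes and single-step growth models}
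\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a large deviations principle at speed $N^2$ for the height function of the asymmetric simple exclusion process on $\ZZ$ in the Euler scaling, from every initial profile. In the totally asymmetric case we give the rate function in closed form. This closes the gap between the upper and lower bounds of Olla and Tsai, and shows that neither of their integrands is the right one. The principle holds for general single-step growth models with local rates, and on tori of any dimension $d$, where the speed is $N^{d+1}$. Its proof controls the intensity of the driving Poisson noise. It needs no monotonicity, integrability or knowledge of invariant measures.
\end{abstract}

\noindent\textbf{Keywords:} large deviations principle; controlled Poisson random measures; exclusion process; random growth; lower tail.

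\medskip
\noindent\textbf{2020 Mathematics Subject Classification:} 60F10; 60K35; 82C22.

\section{Introduction and main results}

\subsection{Introduction}

This article determines the large deviations of the random interface
\begin{equation}\label{eq:sde}
h_t(x)=h_0(x)+\sum_{\sigma=\pm1}\sigma\int_0^t\!\!\int_0^\infty \mathbf 1\{r\le c_\sigma(x,h_{s-})\}\,\Pi_{x,\sigma}(ds,dr),\qquad x\in\ZZ^d .
\end{equation}
The $\Pi_{x,\sigma}$ are Poisson random measures of unit intensity, and the local rates $c_\sigma$ keep the increments of $h_t$ in $\{0,1\}$. For $d=1$ these increments form an exclusion process and $h$ is its integrated current. Constant rates give the asymmetric simple exclusion process (ASEP) and its totally asymmetric case (TASEP). The rescaled interface
\begin{equation}\label{eq:scaling}
u_N(t,\xi)=N^{-1}h_{Nt}(N\xi)
\end{equation}
is driven by jumps of size $1/N$ with intensity of order $N$ at each site. We prove a large deviations principle (LDP) for $u_N$ at speed $N^{d+1}$ and identify its rate function.

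For the TASEP, $u_N$ converges to the Hopf--Lax solution of $\partial_tu=\chi(\partial_\xi u)$, where $\chi(\rho)=\rho(1-\rho)$ \cite{Rez}. Its deviations are of two kinds. Growth can be slowed by acting on a few sites, which has probability $e^{-O(N)}$. This regime was studied by Jensen \cite{Jen} and Varadhan \cite{Var}, and the LDP is due to Quastel and Tsai \cite{QT}. See \cite{DZhu} for the corresponding one-point result for the ASEP. To accelerate growth one has to act on a positive fraction of all sites, which has probability $e^{-O(N^2)}$. In last passage percolation this is the lower tail. Exact formulas give the one-point rate function for special initial data. This was done for the TASEP by Johansson \cite{Joh}, and for the $q$-deformed polynuclear growth and stochastic six-vertex models by Das, Liao and Mucciconi \cite{DLM1,DLM2}.

The functional problem at speed $N^2$ was taken up by Olla and Tsai \cite{OT}. Write $j=\partial_tu$, $\rho=\partial_\xi u$ and $\ell(g)=g\ln g-g+1$. For the TASEP they prove a large deviations upper bound and a lower bound, with the respective integrands
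\begin{equation}\label{eq:OT}
\big(\rho\wedge(1-\rho)\big)\,\ell\Big(1\vee\frac{j}{\rho\wedge(1-\rho)}\Big)
\qquad\text{and}\qquad
\chi(\rho)\,\ell\Big(1\vee\frac{j}{\chi(\rho)}\Big).
\end{equation}
These do not match. To our knowledge, both the existence of the LDP and the form of its rate function have remained open, already for the TASEP.

Our starting point is the treatment of equations with small, accelerated jump noise by de Oliveira Gomes and H\"ogele \cite{GH}. It rests on the variational formula of Budhiraja, Dupuis and Maroulas \cite{BDM}, which expresses a logarithmic probability as the least entropy cost of a predictable change of the jump intensity. In \cite{GH} this is combined with a localization and with an explicit control that steers the system between nearby states at small cost. We use counterparts of all three ingredients.

One step does not carry over. In finite dimension deterministic controls are asymptotically optimal. For the TASEP a deterministic, slowly varying acceleration gives the second integrand in \eqref{eq:OT}, and a control that reacts to the microscopic configuration does better. We therefore define the local cost by a control problem in a large space-time cube. The main observation is that the maximum and the minimum of independent controlled interfaces are again controlled interfaces, with intensities bounded by the sum of the original ones. Nearly optimal controls in different cubes can thus be glued together without knowing what they are.

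Gluing by maxima and minima is familiar from the variational principles for static random surfaces of Cohn, Kenyon and Propp \cite{CKP}, Sheffield \cite{She}, and Lammers and Tassy \cite{LT}. Our upper bound uses the blow-up argument of Fonseca and M\"uller \cite{FM}. The closed formula for the TASEP requires the principal eigenvalue of a tilted generator on a ring. Its computation by the Bethe ansatz goes back to Gwa and Spohn \cite{GS}, Derrida and Lebowitz \cite{DL}, and Derrida and Appert \cite{DA}. The discrete-time analogue, the five-vertex model, is solved by de Gier, Kenyon and Watson \cite{GKW}. We claim no novelty for that method, and include a short rigorous version of the computation.

The rest of this section gives the setting and the results. Section~\ref{sec:ldp} proves the LDP. Section~\ref{sec:excl} evaluates the rate function for exclusion processes. The appendix contains the proofs of the technical estimates.

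\subsection{The setting}

\paragraph{The rates.}
Let $\hH$ be the set of $h:\ZZ^d\to\ZZ$ with $h(x+e_i)-h(x)\in\{0,1\}$ for all $x$ and $i$. It is closed under pointwise maxima and minima. The move $(x,\sigma)$ adds $\sigma=\pm1$ to $h(x)$. It is \emph{admissible} if the result $h^{x,\sigma}$ lies in $\hH$. At most one move is admissible at each site.

\begin{condition}\label{hyp:A}
The rates satisfy the following.
\begin{itemize}
\item[\textbf{A.1:}] For some $r_0\in\NN$, $c_\sigma(x,h)$ is a fixed nonnegative function of $(h(x+y)-h(x))_{|y|_\infty\le r_0}$. It vanishes if $(x,\sigma)$ is not admissible.
\item[\textbf{A.2:}] Every admissible upward move has positive rate. Either the same holds for downward moves (the \emph{two-sided case}), or $c_{-}\equiv0$ (the \emph{one-sided case}).
\end{itemize}
\end{condition}

The nonzero rates lie in an interval $[c_*,c^*]\subset(0,\infty)$. For $d=1$, place a particle at $x+\frac12$ if $h(x+1)-h(x)=1$. An upward move is then a particle jump to the left. The ASEP has $c_+=p$ and $c_-=q$ on admissible moves, with $p>q\ge0$. The TASEP is the case $p=1$, $q=0$.

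\paragraph{The process and its initial state.}
In \eqref{eq:scaling} we extend $h_t$ to $\RR^d$ by multilinear interpolation. Let $\xX$ be the space of Lipschitz functions on $\RR^d$ with gradient in $[0,1]^d$, equipped with locally uniform convergence. Fix $T>0$. Then $u_N$ is a random element of the Skorokhod space $\DD([0,T],\xX)$.

\begin{condition}\label{hyp:B}
The initial states $h_0=h_0^N$ are deterministic, $u_N(0,\cdot)\to u_0$ in $\xX$, and one of the following holds.
\begin{itemize}
\item[\textbf{B.1:}] (The line.) We have $d=1$, and all $\Pi_{x,\sigma}$ are independent. We set $V=\ZZ$ and $\XX=\RR$.
\item[\textbf{B.2:}] (The torus.) We have $d\ge1$, and $h_0^N$ belongs to
\[
\hH_{N,k}=\{h\in\hH:\ h(\cdot+Ne_i)=h+k_i,\ i=1,\dots,d\},
\]
where $k=k^N$ and $k^N/N\to\bar\rho\in(0,1)^d$. The $\Pi_{x,\sigma}$ are independent for $x\in V=\{0,\dots,N-1\}^d$ and are repeated periodically. We set $\XX=[0,1)^d$.
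\end{itemize}
\end{condition}

The process \eqref{eq:sde} exists by the usual graphical construction.

\paragraph{The controlled processes.}
Let $V'\subset\ZZ^d$. A \emph{controlled process on $V'$} is an $\hH$-valued adapted process $h$ with c\`adl\`ag coordinates, on any filtered probability space, with the following properties. The coordinates in $V'$ jump only by $\pm1$, and no two of them jump at the same time. For $x\in V'$, the counting process of the moves $(x,\sigma)$ has a predictable intensity $a_\sigma(t,x)$.

Put $\psi(a,c)=c\,\ell(a/c)$, with $\psi(0,0)=0$ and $\psi(a,0)=\infty$ for $a>0$. The \emph{cost} of $h$ in a Borel set $B\subset[0,\infty)\times V'$ is
\[
\eE(h;B)=\EE\sum_{x,\sigma}\int\mathbf 1_B(t,x)\,\psi\big(a_\sigma(t,x),c_\sigma(x,h_{t-})\big)\,dt .
\]

\subsection{Statement of the main results}

\subsubsection{The LDP for $(u_N)$}

Let $V_n=\{0,\dots,n-1\}^d$ and $v=(j,\rho)\in\RR\times\RR^d$. An \emph{$(n,v,\delta)$-competitor} is a controlled process on $V_n$ such that almost surely
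\[
|h_t(x)-jt-\rho\cdot x|\le\delta n\qquad\text{for all }t\in[0,n],\ x\in V_n .
\]
Let $e_n(v,\delta)$ be the infimum of $n^{-d-1}\eE(h;[0,n]\times V_n)$ over all competitors, with $\inf\emptyset=\infty$. Define
\begin{equation}\label{eq:L}
L(v)=\sup_{\delta>0}\,\liminf_{n\to\infty}e_n(v,\delta).
\end{equation}
For $u\in\DD([0,T],\xX)$ write $Du=(\partial_tu,\nabla u)$ and set
\begin{equation}\label{eq:I}
I(u)=\int_0^T\!\!\int_\XX L(Du)\,d\xi\,dt ,
\end{equation}
provided that $u$ is continuous, $u(0,\cdot)=u_0$, the distribution $\partial_tu$ is integrable on bounded sets and, on the torus, $u(t,\xi)-\bar\rho\cdot\xi$ is $\ZZ^d$-periodic in $\xi$. Otherwise set $I(u)=\infty$.

\begin{theorem}\label{thm:ldp}
Assume Hypotheses \ref{hyp:A} and \ref{hyp:B}. Then $L$ is convex and lower semicontinuous, and $I$ is convex with compact sublevel sets. For every open $O$ and every closed $F$ in $\DD([0,T],\xX)$,
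\[
\liminf_{N\to\infty}\frac{\ln\PP(u_N\in O)}{N^{d+1}}\ge-\inf_OI,
\qquad
\limsup_{N\to\infty}\frac{\ln\PP(u_N\in F)}{N^{d+1}}\le-\inf_FI .
\]
\end{theorem}

\subsubsection{The identification of the rate function}

For $\gamma\in\RR$ let $\Lambda_{N,k}(\gamma)$ be the Perron eigenvalue of the tilted generator
\[
\mathcal L_\gamma f(h)=\sum_{x\in V_N}\sum_{\sigma}c_\sigma(x,h)\big(e^{\sigma\gamma}f(h^{x,\sigma})-f(h)\big).
\]
It acts on functions on the finite set of $h\in\hH_{N,k}$ modulo additive constants, and moves are repeated periodically.

\begin{theorem}\label{thm:eig}
Assume Hypothesis \ref{hyp:A} and let $k^N/N\to\rho\in(0,1)^d$. Then $N^{-d}\Lambda_{N,k^N}(\gamma)$ has a finite limit $\Lambda(\gamma,\rho)$ for every $\gamma\in\RR$, and
\[
L(j,\rho)=\sup_{\gamma\in\RR}\big(\gamma j-\Lambda(\gamma,\rho)\big).
\]
\end{theorem}

\begin{theorem}\label{thm:tasep}
For the TASEP, $L(j,\rho)=0$ if $\rho\in[0,1]$ and $0\le j\le\chi(\rho)$. If $\rho\in(0,1)$ and $j>\chi(\rho)$, there is a unique $\varphi\in(0,\pi)$ with
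\begin{equation}\label{eq:j}
j=\frac{\sin(\rho\varphi)\,\sin((1-\rho)\varphi)}{\varphi\,\sin\varphi},
\end{equation}
and, with $\mathsf B(x)=\int_0^xy\cot y\,dy$,
\begin{equation}\label{eq:Ltasep}
L(j,\rho)=\frac j\pi\Big(\mathsf B(\rho\varphi)+\mathsf B((1-\rho)\varphi)-\mathsf B(\varphi)\Big)-\frac\varphi\pi\big(j-\chi(\rho)\big).
\end{equation}
In all other cases $L(j,\rho)=\infty$.
\end{theorem}

\begin{corollary}\label{cor:asep}
For the ASEP, $L(j,\rho)=0$ if and only if $\rho\in[0,1]$ and $0\le j\le(p-q)\chi(\rho)$. For the step initial state $h_0(x)=x\vee0$ on $\ZZ$ and every $\alpha\in\RR$,
\[
\lim_{N\to\infty}N^{-2}\ln\PP\big(h_N(0)\ge\alpha N\big)=-\Psi(\alpha),
\qquad \Psi(\alpha)=\min\{I(u):u(1,0)\ge\alpha\},
\]
where $T=1$. The function $\Psi$ is finite and convex, and it is positive exactly for $\alpha>(p-q)/4$.
\end{corollary}

\subsection{Extensions and remarks}

\begin{remark}
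\begin{enumerate}
\item Expanding \eqref{eq:j} and \eqref{eq:Ltasep} at $\varphi=0$ gives
\[
L(j,\rho)\sim\frac{2\sqrt3}{5\pi}\,\frac{(j-\chi(\rho))^{5/2}}{\chi(\rho)^2}\qquad\text{as }j\downarrow\chi(\rho),
\]
in agreement with the tail exponent $5/2$ of \cite{DL}. In this regime the first integrand in \eqref{eq:OT} vanishes and the second is quadratic. So $L$ lies strictly between them there.
\item Hypothesis \ref{hyp:A} covers nearest-neighbour exclusion processes with any positive local speed change. These need not be attractive, and their hydrodynamic limit need not be known. For $d\ge2$ it covers the single-step growth model, with or without evaporation.
\item For $d\ge2$ we treat only the torus. We obtain a closed formula for $L$ only for the TASEP. For the other models $L$ is characterized by Theorem \ref{thm:eig}.
\end{enumerate}
\end{remark}

\section{The large deviations principle}\label{sec:ldp}

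Hypotheses \ref{hyp:A} and \ref{hyp:B} are in force throughout this section.

\subsection{The control approach}

\paragraph{Notation.}
For $\rho\in[0,1]^d$ let $m(\rho)=\min_i\big(\rho_i\wedge(1-\rho_i)\big)$. Let $\mathcal D=\RR\times(0,1)^d$ in the two-sided case and $\mathcal D=(0,\infty)\times(0,1)^d$ in the one-sided case.

A \emph{finite chain} is either the process on the torus or, for $d=1$ and a fixed $R\in\NN$, the process in which only the sites $|x|<RN$ are allowed to move. In the latter case $V$ denotes this set of sites.

For a continuous path $u$, the sets
\[
O_\beta(u)=\Big\{u':\ \sup_{t\le T,\ |\xi|_\infty\le1/\beta}|u'(t,\xi)-u(t,\xi)|<\beta\Big\},\qquad\beta>0,
\]
form a base of neighbourhoods of $u$ in the Skorokhod topology.

\paragraph{Technical estimates.}
We use three elementary inequalities. The first is Young's inequality,
\begin{equation}\label{eq:young}
\lambda a\le\psi(a,c)+ce^\lambda,\qquad\lambda\ge0 .
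\end{equation}
Next, if $|\partial_if|\le1$ for all $i$ and $Q\subset\RR^d$ is a cube of side $b$, then
\begin{equation}\label{eq:avg}
\sup_Q|f|\le db+b^{-d}\int_Q|f| .
\end{equation}
Finally, let $c,c_1,c_2,c_3\in\{0\}\cup[c_*,c^*]$ and $0\le a\le a_1+a_2+a_3$, with $a_i\ge0$, and suppose that $c>0$ if $a>0$. Then for every $\theta>0$
\begin{equation}\label{eq:three}
\psi(a,c)\le(1+\theta)\psi(a_1,c_1)+C_\theta\big(1+\psi(a_2,c_2)+\psi(a_3,c_3)\big),
\end{equation}
where $C_\theta$ depends only on $\theta,c_*,c^*$.

Inequality \eqref{eq:three} and the next four lemmas are proved in the appendix. The first lemma is the form of the variational formula of \cite{BDM} that we need.

\begin{lemma}\label{lem:var}
Let $A$ be a measurable set of paths on $[0,\tau]$.
\begin{enumerate}
\item If $\PP(h\in A)>0$, then under $\PP(\,\cdot\mid h\in A)$ the solution of \eqref{eq:sde} is a controlled process on $V$, and $\eE(h;[0,\tau]\times V)\le-\ln\PP(h\in A)$.
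\item Let $h$ be a finite chain. Let $h'$ be a controlled process on $V$ with the same state space and the same deterministic initial state. If $h'\in A$ almost surely, then $\PP(h\in A)\ge\exp(-\eE(h';[0,\tau]\times V))$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:mod}
For every cube $Q\subset\RR^d$ and every $\beta>0$,
\[
\lim_{\tau\to0}\limsup_{N\to\infty}N^{-d-1}\ln\PP\Big(\sup_{|t-t'|\le\tau,\ \xi\in Q}|u_N(t,\xi)-u_N(t',\xi)|>\beta\Big)=-\infty .
\]
\end{lemma}

The other two lemmas express controllability. One can follow a given surface at bounded cost per unit volume, and one can reach a nearby higher state at small cost.

\begin{lemma}\label{lem:track}
Let $0<\kappa\le\frac12$, $K>0$ and $\tau=\kappa/K$. Let $G:[0,\infty)\times\ZZ^d\to\RR$ satisfy $G(t,x+e_i)-G(t,x)\in[\kappa,1-\kappa]$. Assume that $G$ is $K$-Lipschitz in $t$ and, in the one-sided case, nondecreasing in $t$. Then there is a controlled process $X^G$ on $\ZZ^d$ with $X^G_0=\lfloor G(0,\cdot)\rfloor$ and $|X^G-G|\le2$. For every $x$ and every window $J=(l\tau,(l+1)\tau]$, $l=0,1,\dots$, it satisfies
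\[
\eE(X^G;J\times\{x\})\le\EE\int_J\sum_\sigma c_\sigma(x,X_t^G)\,dt+\big|\lfloor G((l+1)\tau,x)\rfloor-\lfloor G(l\tau,x)\rfloor\big|\,\ln^+\frac1{c_*\tau}.
\]
In particular this cost is at most $c^*\tau+\ln^+(1/(c_*\tau))$. If $G(t,\cdot+Ne_i)=G(t,\cdot)+k_i$ for all $i$, the same holds with an $\hH_{N,k}$-valued controlled process on $V_N$.
\end{lemma}

\begin{lemma}\label{lem:steer}
Let $\theta\in(0,1]$, and let $f,f'$ be states of a finite chain with $f\le f'\le f+3d\theta N$. For $N$ large, the chain started at $f$ reaches $f'$ by upward moves only, and is there at time $\theta N$, with probability at least
\[
\exp\big(-C\theta\ln(2/\theta)N^{d+1}\big).
\]
The constant $C$ depends only on $d$, the rates, and $R$ or $\bar\rho$.
\end{lemma}

\subsection{Gluing of controls and properties of the local cost}

\begin{lemma}\label{lem:bounds}
The function $L$ is lower semicontinuous. It is infinite if $\rho\notin[0,1]^d$ and, in the one-sided case, if $j<0$. Moreover
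\begin{align}
L(j,\rho)&\ge\lambda|j|-2c^*e^\lambda m(\rho)&&\text{for }\rho\in[0,1]^d,\ \lambda\ge0,\label{eq:Llow}\\
L(j,\rho)&\le2c^*m(\rho)+|j|\ln^+\frac{|j|}{c_*m(\rho)}&&\text{for }(j,\rho)\in\mathcal D.\label{eq:Lup}
\end{align}
\end{lemma}

\begin{proof}
If $|v-v'|_1\le\delta$, then $e_n(v,2\delta)\le e_n(v',\delta)$. This gives lower semicontinuity. In the two cases listed, no competitor has finite cost when $\delta$ is small and $n$ is large.

If a move at $x$ is admissible, then in each direction $i$ one of the two increments adjacent to $x$ is $0$ and the other is $1$. Count these increments along the lines in a direction that realizes $m(\rho)$. For every competitor and every $t\le n$ we get
\begin{equation}\label{eq:count}
\sum_{x\in V_n}\sum_\sigma c_\sigma(x,h_t)\le2c^*n^d\big(m(\rho)+2\delta+1/n\big).
\end{equation}
A competitor makes at least $(|j|-2\delta)n^{d+1}$ moves in $[0,n]\times V_n$. So \eqref{eq:young} and \eqref{eq:count} give \eqref{eq:Llow}.

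For \eqref{eq:Lup}, apply Lemma \ref{lem:track} with $G=jt+\rho\cdot x$, $\kappa=m(\rho)$ and $K=|j|\vee c_*m(\rho)$. For every $\delta$, the process $X^G$ is a competitor once $n$ is large, and \eqref{eq:count} applies to it.
\end{proof}

Call a continuous function $g:[0,T]\times\RR^d\to\RR$ \emph{polygonal} if it has two properties. First, $Dg$ takes finitely many values, all in $\mathcal D$. Second, for each closed cube $Q$, the set $[0,T]\times Q$ is a finite union of convex polytopes with disjoint interiors on which $g$ is affine.

\begin{proposition}\label{prop:glue}
Let $g$ be polygonal, $Q$ a half-open cube and $\theta>0$. Let $\varepsilon_N\to0$ in $\RR^d$, and put
\[
G(t,x)=Ng(t/N,x/N)+\varepsilon_N\cdot x .
\]
For large $N$ there are controlled processes $h^N$ on $\ZZ^d\cap NQ$ such that $h^N_0=\lfloor G(0,\cdot)\rfloor$, the difference $h^N-G$ is bounded uniformly in $N$ by a deterministic constant, and
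\[
\limsup_{N\to\infty}N^{-d-1}\eE\big(h^N;[0,NT]\times(\ZZ^d\cap NQ)\big)\le\int_0^T\!\!\int_QL(Dg)+\theta .
\]
If $Q=[0,1)^d$ and $G(t,\cdot+Ne_i)=G(t,\cdot)+k_i$, then $h^N$ can be taken $\hH_{N,k}$-valued.
\end{proposition}

\begin{proof}
\emph{Step 1: the ingredients.}
Choose $\kappa>0$ such that every value $(j,\rho)$ of $Dg$ has $m(\rho)\ge3\kappa$ and, in the one-sided case, $j\ge\kappa$. Let $K=1+\max|j|$. Extend $G$ constantly in time beyond $NT$, and let $X=X^G$ be given by Lemma \ref{lem:track}.

Fix $\delta>0$. For each value $v$ of $Dg$, use \eqref{eq:L} to choose $n=n(v)\ge(7\vee r_0)/\delta$ and an $(n,v,\delta)$-competitor of cost at most $(L(v)+\delta)n^{d+1}$. These choices do not depend on $N$.

Let $P\subset[0,T]\times\overline Q$ be one of the polytopes, with gradient $v$. Take all cubes $B=z+[0,n]^{d+1}$, $z\in n\ZZ^{d+1}$, that lie in $NP$. Doing this for each $P$ gives cubes with disjoint interiors. They cover $N([0,T]\times Q)$ except for points within bounded distance of the faces of the dilated polytopes.

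To each cube $B$ we attach two processes, independent of each other and of all the others. The first, $Y^B$, is a copy of the competitor translated to $B$ and kept constant outside the time range of $B$. Since $\delta n\ge7$ and $\varepsilon_N\to0$, for large $N$ we can add an integer to it so that
\[
G+3\le Y^B\le G+3\delta n\qquad\text{at the sites and times in the interior of }B.
\]
The second is $Z^B=X^{G+w_B}$, where
\[
w_B(z)=\kappa\,\dist_\infty(z,B^c)-5 .
\]
Lemma \ref{lem:track} applies to $G+w_B$ with the same $\kappa$ and $K$ once $|\varepsilon_N|_\infty\le\kappa$.

\smallskip
\emph{Step 2: the glued process.}
Define
\[
h=X\vee(Y^B\wedge Z^B)\ \text{ on each cube }B,\qquad h=X\ \text{ elsewhere}.
\]
Where $\dist_\infty(\cdot,B^c)<1/\kappa$ we have $Z^B<G-2\le X$, so $h=X$. As $1/\kappa>1$, any two neighbouring sites are governed by a common formula. Hence $h_t\in\hH$. For the same reason no jump is created when a cube begins or ends, and $h_0=X_0$. Clearly $|h-G|\le2+3\delta\max_vn(v)$.

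Independent counting processes with intensities have no common jumps. A jump of one of $X,Y^B,Z^B$ at $x$ changes $h(x)$ by the same amount or not at all, and the left limits decide which. So $h$ is a controlled process. Its intensities are bounded by the sum of those of the three processes in the interior of $B$, and equal those of $X$ elsewhere. The process $h$ makes only admissible moves, and only upward ones in the one-sided case. By Hypothesis \ref{hyp:A}.2, its intensities vanish almost everywhere on the set where its rates vanish.

\smallskip
\emph{Step 3: the cost.}
Where $\dist_\infty(\cdot,B^c)\ge(3\delta n+7)/\kappa$ we have $Z^B\ge Y^B>X$, so $h=Y^B$. Call the set $\{\dist_\infty(\cdot,B^c)>5\delta n/\kappa\}$ the \emph{core} of $B$. In the core, $h$ and $Y^B$ have the same intensities and the same rates, and hence the same cost.

Outside the cores we use \eqref{eq:three} with a parameter $\theta'$, taking for $a_1$ the intensity of $Y^B$ (or zero, outside the interiors of the cubes). Consider the windows of Lemma \ref{lem:track} that meet the complement of the cores. Their total length, summed over the sites, is at most $C\delta N^{d+1}+O(N^d)$, where $C$ does not depend on $\delta$. By Lemma \ref{lem:track}, the costs of $X$ and of the $Z^B$ in these windows obey a bound of the same form. Therefore
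\[
\limsup_{N\to\infty}N^{-d-1}\eE\big(h;[0,NT]\times(\ZZ^d\cap NQ)\big)\le(1+\theta')\int_0^T\!\!\int_Q\big(L(Dg)+\delta\big)+C\,C_{\theta'}\,\delta .
\]
Choose first $\theta'$ and then $\delta$ small. In the periodic case, use the periodic version of $X$ and repeat the modifications in the cubes periodically.
\end{proof}

\begin{proposition}\label{prop:convex}
The function $L$ is convex on $\RR^{d+1}$ and continuous on $\mathcal D$. Moreover $L(0,\rho)=0$ for all $\rho\in[0,1]^d$.
\end{proposition}

\begin{proof}
Let $v\ne v'$ lie in $\mathcal D$, with midpoint $\bar v$. For $b>0$ the function
\[
g_b(z)=\bar v\cdot z+b\,\dist\Big(\frac{(v-v')\cdot z}{2b},\,2\ZZ\Big)
\]
is polygonal, with gradients $v$ and $v'$. Apply Proposition \ref{prop:glue} with $T=1$ and $Q=[0,1)^d$. If $b<\delta$, the resulting processes are $(N,\bar v,\delta)$-competitors for large $N$. Thus
\[
\limsup_{N\to\infty}e_N(\bar v,\delta)\le\int_{[0,1]^{d+1}}L(Dg_b).
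\]
The right side tends to $\frac12(L(v)+L(v'))$ as $b\to0$. So $L$ is midpoint convex on $\mathcal D$. Being finite and lower semicontinuous, it is convex and continuous there.

Let $\rho\in[0,1]^d$ and $l\ge3$. Put $v_l=(c_*/l,\rho^l)\in\mathcal D$, where $\rho^l_i=1/l+(1-2/l)\rho_i$. This point is a convex combination of the two points obtained by replacing $\rho^l_1$ with $1/l$ and with $1-1/l$. By \eqref{eq:Lup}, $L(v_l)\le2c^*/l$. Since $v_l\to(0,\rho)$, we get $L(0,\rho)=0$.

By Lemma \ref{lem:bounds}, $L$ is infinite outside $\mathcal D\cup(\{0\}\times[0,1]^d)$. Hence every $v$ with $L(v)<\infty$ is a limit of points of $\mathcal D$ along which $L$ tends to $L(v)$. Lower semicontinuity now extends convexity to $\RR^{d+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ldp}}

\begin{proposition}\label{prop:upper}
For every continuous path $u$,
\[
\inf_{\beta>0}\limsup_{N\to\infty}N^{-d-1}\ln\PP(u_N\in O_\beta(u))\le-I(u).
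\]
\end{proposition}

\begin{proof}
Suppose that the left side equals $-M>-\infty$. Along a subsequence there are $\beta_N\to0$ with
\[
\PP(u_N\in O_{\beta_N}(u))\ge e^{-(M+o(1))N^{d+1}} .
\]
Condition on these events. By Lemma \ref{lem:var} we obtain controlled processes of total cost at most $(M+o(1))N^{d+1}$. Their rescalings converge to $u$ locally uniformly, with a deterministic error. In particular $u(0,\cdot)=u_0$, and $u$ has the required periodicity on the torus.

\smallskip
\emph{Step 1: regularity.}
The functions $U_N(t,\xi)=N^{-1}\EE h_{Nt}(\lfloor N\xi\rfloor)$ converge to $u$, and $\partial_tU_N=\EE(a_+-a_-)(Nt,\lfloor N\xi\rfloor)$. By \eqref{eq:young}, for Borel sets $B\subset[0,T]\times\XX$ and large $N$,
\[
\int_B|\partial_tU_N|\le\lambda^{-1}\big(M+1+c^*e^\lambda|B|\big)\qquad\text{for all }\lambda>0 .
\]
These derivatives are therefore uniformly integrable on bounded sets. By the Dunford--Pettis theorem, $\partial_tu$ is integrable on bounded sets.

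\smallskip
\emph{Step 2: blow-up.}
Let $\nu_N$ be the image of the measure $N^{-d-1}\eE(h;\cdot)$ under $z\mapsto z/N$. Along a further subsequence $\nu_N\to\nu$ vaguely, and $\nu$ has mass at most $M$. Let $\dot\nu$ be the density of its absolutely continuous part.

Almost every $z_0=(t_0,\xi_0)$ in the interior of $[0,T]\times\XX$ is a Lebesgue point of $Du$ and satisfies $b^{-d-1}\nu(z_0+[0,b]^{d+1})\to\dot\nu(z_0)$ as $b\to0$. Fix such a point, let $v=Du(z_0)$, and put
\[
f_b(z)=b^{-1}\big(u(z_0+bz)-u(z_0)\big)-v\cdot z,\qquad z\in[0,1]^{d+1}.
\]
Then $Df_b\to0$ in $L^1$. By \eqref{eq:avg} on small subcubes, the oscillation of $f_b$ in time tends to zero uniformly in space. The time average of $f_b$ is uniformly Lipschitz and its gradient tends to zero in $L^1$, so its oscillation also tends to zero. As $f_b(0)=0$, it follows that $f_b\to0$ uniformly.

Fix $\delta>0$ and take $b$ so small that $|f_b|\le\delta/2$. Translate the conditioned process by $(Nt_0,\lceil N\xi_0\rceil)$ and subtract $\lfloor Nu(z_0)\rfloor$. For large $N$ this is an $(n,v,\delta)$-competitor with $n=\lfloor bN\rfloor$. Hence
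\[
\nu(z_0+[0,b]^{d+1})\ge\limsup_N\nu_N(z_0+[0,b]^{d+1})\ge b^{d+1}\liminf_ne_n(v,\delta).
\]
Let $b\to0$ and then $\delta\to0$. We get $\dot\nu(z_0)\ge L(Du(z_0))$, and integration gives $I(u)\le M$.
\end{proof}

On the line, the lower bound needs a localization to a finite chain. For $R>0$ define
\[
f_R^+(\xi)=u_0(R)\wedge\big(u_0(-R)+\xi+R\big),\qquad
f_R^-(\xi)=u_0(-R)\vee\big(u_0(R)+\xi-R\big).
\]
On $[-R,R]$ these are the largest and the smallest profile that agree with $u_0$ at $\pm R$.

\begin{lemma}\label{lem:clip}
On the line, if $I(u)<\infty$, then $f_R^-\vee(u\wedge f_R^+)\to u$ locally uniformly as $R\to\infty$.
\end{lemma}

\begin{proof}
The functions $f_R^+$ increase and the functions $f_R^-$ decrease with $R$. By Dini's theorem it suffices to show that $\lim f_R^-\le u\le\lim f_R^+$. This amounts to four inequalities.

We first prove $u\le u_0(+\infty)$, and may assume that the right side is finite. Let $A(\xi)=\int_0^T|\partial_tu(t,\xi)|\,dt$. Then $|u(t,\xi)-u_0(\xi)|\le A(\xi)$ for almost every $\xi$ and all $t$. Apply \eqref{eq:Llow} with $\lambda=1$, once with $m(\rho)\le\frac12$ and once with $m(\rho)\le\rho$. For almost every $\xi>0$ this gives
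\[
\int_\xi^{\xi+1}A\le C,\qquad
\int_0^\xi A\le I(u)+C\int_0^T\big(u(t,\xi)-u(t,0)\big)\,dt\le C'\big(1+A(\xi)\big).
\]
By the first bound, $A$ stays bounded along a sequence of such points tending to infinity. By the second, $A$ is then integrable on $(0,\infty)$. So there are such points $\xi_l\to\infty$ with $A(\xi_l)\to0$. For large $l$ we have $u(t,\xi)\le u(t,\xi_l)\le u_0(\xi_l)+A(\xi_l)$, and the claim follows.

The argument used only \eqref{eq:Llow}, which is invariant under $j\mapsto-j$ and $\rho\mapsto1-\rho$. Applying it to $-u(t,-\xi)$, to $\xi-u(t,\xi)$ and to $\xi+u(t,-\xi)$ gives the other three inequalities.
\end{proof}

\begin{proposition}\label{prop:lower}
If $I(u)<\infty$ and $\beta>0$, then $\liminf_NN^{-d-1}\ln\PP(u_N\in O_\beta(u))\ge-I(u)$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a finite chain.}
On the torus let $Q=[0,1)^d$. On the line let $Q=[-R,R)$, with an integer $R>1/\beta$ so large that the error in Lemma \ref{lem:clip} is below $\beta/2$ for $|\xi|\le1/\beta$.

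With probability $e^{-O(N)}$, the Poisson measures at the sites $RN\le|x|<RN+r_0$ have no point in $[0,NT]\times[0,c^*]$. This event is independent of the noise at the sites $|x|<RN$, and on it these sites follow the finite chain. It therefore suffices to prove the bound for the finite chain.

\smallskip
\emph{Step 2: approximation.}
Let $\theta\in(0,1)$ with $\theta<T$. We claim that there is a polygonal $g$ with
\begin{equation}\label{eq:approx}
u+\theta\le g\le u+2\theta\ \text{ on }[0,T]\times Q,\qquad\int_0^T\!\!\int_QL(Dg)\le I(u)+\theta ,
\end{equation}
and with $g-\bar\rho\cdot\xi$ periodic on the torus.

Extend $u$ constantly in time outside $[0,T]$. This adds no cost, since $L(0,\rho)=0$. Mollify in space and time, which does not increase the cost by Jensen's inequality. Then take a convex combination that gives a small weight to $t+\bar\rho\cdot\xi$, where $\bar\rho=\frac12$ on the line. The result is smooth, and on $[0,T]\times\overline Q$ its gradient lies in a compact subset of $\mathcal D$, where $L$ is continuous. Affine interpolation on a fine regular simplicial grid, followed by the addition of $3\theta/2$, gives \eqref{eq:approx}. On the line, continue $g$ outside $Q$ with spatial slope $\frac12$.

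Let $h^N$ be given by Proposition \ref{prop:glue}, with $\varepsilon_N=k^N/N-\bar\rho$ on the torus and $\varepsilon_N=0$ on the line. Its cost is at most $(I(u)+2\theta+o(1))N^{d+1}$.

\smallskip
\emph{Step 3: localization of the control.}
Let $f$ denote the initial state of the chain. On the torus put $\hat h=h^N$. On the line define, for $|x|\le RN$,
\[
F^+(x)=f(RN)\wedge\big(f(-RN)+x+RN\big),\qquad F^-(x)=f(-RN)\vee\big(f(RN)+x-RN\big),
\]
and let $F^\pm=f$ elsewhere. Then $F^\pm\in\hH$ and $F^-\le f\le F^+$. The process
\[
\hat h=F^-\vee(h^N\wedge F^+)
\]
is a controlled process with values in the state space of the finite chain. Its intensities are at most those of $h^N$.

At any time, $\hat h$ is built on $[-RN,RN]$ from $h^N$ and four affine functions of slope $0$ or $1$. The difference of any two of these five functions is monotone in $x$. So $[-RN,RN]$ splits into at most $21$ intervals, on each of which all differences have constant sign in $\{-,0,+\}$. Consider a site at distance more than $r_0$ from their endpoints. Either $F^-<h^N<F^+$ around it, and then $\hat h$ and $h^N$ have the same intensities and rates there. Or $\hat h$ has constant slope $0$ or $1$ around it, and then no move is admissible and no cost is incurred. At the boundedly many remaining sites we use \eqref{eq:three}. Thus in both geometries
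\begin{equation}\label{eq:costhat}
\eE(\hat h;[0,NT]\times V)\le(1+\theta)\big(I(u)+2\theta+o(1)\big)N^{d+1}+O(N).
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
The state $\hat h_0$ is deterministic, and $f\le\hat h_0\le f+3\theta N$ for large $N$ by \eqref{eq:approx}. Require the chain to move up from $f$ to $\hat h_0$ during $[0,\theta N]$, as in Lemma \ref{lem:steer}. Then require it, with time delay $\theta N$, to stay within the deterministic bounds that Proposition \ref{prop:glue} gives for $\hat h$. If $\theta$ is small and $N$ is large, these requirements imply $u_N\in O_\beta(u)$. This follows from \eqref{eq:approx}, the continuity of $u$ and the choice of $R$. The Markov property, Lemmas \ref{lem:steer} and \ref{lem:var}, and \eqref{eq:costhat} give
\[
\liminf_{N\to\infty}N^{-d-1}\ln\PP(u_N\in O_\beta(u))\ge-C\theta\ln(2/\theta)-(1+\theta)(I(u)+2\theta).
\]
Let $\theta\to0$.
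\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ldp}]
The properties of $L$ were shown above, and they make $I$ convex. Proposition \ref{prop:lower} gives the bound for open sets.

Let $F$ be closed, and suppose that $N^{-d-1}\ln\PP(u_N\in F)\to-M>-\infty$ along a subsequence. By Lemma \ref{lem:mod}, the laws of $u_N$ conditioned on $F$ are tight, and their limit points are carried by the continuous paths in $F$. Pass to a convergent subsequence and take such a path $u$ in the support of the limit. Then $\liminf_N\PP(u_N\in O_\beta(u)\mid u_N\in F)>0$ for each $\beta$. Proposition \ref{prop:upper} gives $I(u)\le M$, which is the bound for closed sets.

By Propositions \ref{prop:upper} and \ref{prop:lower}, at every continuous path $u$ the value $-I(u)$ is the infimum of $\limsup_NN^{-d-1}\ln\PP(u_N\in O)$ over the open neighbourhoods $O$ of $u$. So $I$ is lower semicontinuous on the closed set of continuous paths. Its sublevel sets are equicontinuous on compact sets by \eqref{eq:Llow} and \eqref{eq:avg}. They are therefore compact by the Arzel\`a--Ascoli theorem.
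\end{proof}

\subsection{A consequence: proof of Theorem \ref{thm:eig}}

We work on the torus with $\bar\rho=\rho$. Given $h,h'\in\hH_{N,k}$, we can add an integer to $h'$ so that $h\le h'\le h+dN$. By Lemma \ref{lem:steer} the chain modulo constants is irreducible. So $\Lambda_N=\Lambda_{N,k}(\gamma)$ is a simple eigenvalue with a positive eigenfunction $f$. With $S_t=\sum_{x\in V_N}(h_t(x)-h_0(x))$ we have
\[
\EE_h\big[e^{\gamma S_t}f(h_t)\big]=e^{t\Lambda_N}f(h).
\]
The row sums of $\mathcal L_\gamma$ show that $|\Lambda_N|\le CN^d$. Taking $t=N$ and using Lemma \ref{lem:steer} with $\theta=1$, we find $\max f/\min f\le e^{CN^{d+1}}$. Consequently
\begin{equation}\label{eq:harnack}
\big|\ln\EE_he^{\gamma S_{NT}}-NT\Lambda_N\big|\le CN^{d+1},
\end{equation}
where $C$ depends on $\gamma$ but not on $T$.

Start from $h_0(x)=\lfloor k\cdot x/N\rfloor$, so that $u_0(\xi)=\rho\cdot\xi$. The quantity
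\[
N^{-d-1}S_{NT}=\int_\XX\big(u_N(T,\xi)-u_N(0,\xi)\big)\,d\xi
\]
is a continuous function of the path. We apply Varadhan's lemma \cite[Theorem 4.3.1]{DZ}. Its moment condition follows from \eqref{eq:harnack} with $2\gamma$ in place of $\gamma$. It gives
\[
\lim_{N\to\infty}\frac{\ln\EE e^{\gamma S_{NT}}}{N^{d+1}}
=\sup_u\Big(\gamma\int_\XX\big(u(T,\cdot)-u_0\big)-I(u)\Big)
=T\sup_j\big(\gamma j-L(j,\rho)\big).
\]
In the last equality, ``$\le$'' is Jensen's inequality, because $\nabla u$ has mean $\rho$. The reverse inequality follows by taking $u=jt+\rho\cdot\xi$.

Divide \eqref{eq:harnack} by $TN^{d+1}$, let $N\to\infty$, and then let $T\to\infty$. This shows that $N^{-d}\Lambda_N\to\sup_j(\gamma j-L(j,\rho))$. Since $L(\cdot,\rho)$ is convex and lower semicontinuous, Legendre duality completes the proof. \qed

\section{The rate function of the exclusion process}\label{sec:excl}

\subsection{Proof of Theorem \ref{thm:tasep}}

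The infinite values of $L$ are given by Lemma \ref{lem:bounds}, and $L(0,\rho)=0$ by Proposition \ref{prop:convex}.

Denote the right side of \eqref{eq:j} by $J(\varphi)$. For $|x|<\pi$ we have $\ln(x^{-1}\sin x)=-\sum_{n\ge1}b_nx^{2n}$ with all $b_n>0$. Hence
\[
\ln J(\varphi)=\ln\chi(\rho)+\sum_{n\ge1}b_n\big(1-\rho^{2n}-(1-\rho)^{2n}\big)\varphi^{2n}.
\]
So $J$ is an increasing bijection from $(0,\pi)$ onto $(\chi(\rho),\infty)$. It suffices to prove \eqref{eq:Ltasep}. Indeed, letting $\varphi\to0$ then gives $L(\chi(\rho),\rho)=0$, and convexity gives $L=0$ for $0\le j\le\chi(\rho)$.

By the continuity of $L$ on $\mathcal D$ we may take $\rho$ rational, and let $N\to\infty$ with $k=\rho N\in\NN$. After a reflection, $\mathcal L_\gamma$ is the generator of $k$ particles on $\ZZ/N\ZZ$ that jump to the right, with weight $e^\gamma$ on each jump.

\paragraph{Step 1: the Bethe roots.}
With principal logarithms, let
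\[
\Phi(w)=(1-\rho)\ln w+\rho\ln(w-1),\qquad w\in\CC\setminus(-\infty,1].
\]
On the upper half-plane $\im\Phi'<0$, so $\Phi$ is injective there. Its boundary values on $(1,\infty)$ and on $(-\infty,0)$ run through the lines $\im=0$ and $\im=\pi$. On $(0,1)$ they run twice through the half-line $\{\im=\pi\rho,\ \re\le s_c\}$, where $s_c=\rho\ln\rho+(1-\rho)\ln(1-\rho)$. Thus $\Phi$ is the Schwarz--Christoffel map onto a slit strip. By reflection, it maps $\CC\setminus(-\infty,1]$ conformally onto
\[
\{|\im|<\pi\}\setminus\{|\im|=\pi\rho,\ \re\le s_c\}.
\]
Let $W$ be its inverse. For $s\in\RR$ and $l=1,\dots,k$ define
\[
\vartheta_l=\frac{\pi(2l-k-1)}N,\qquad w_l=W(s+\ii\vartheta_l),\qquad\gamma_N(s)=\frac1k\sum_{l}\ln w_l .
\]
Since $|\vartheta_l|<\pi\rho$, the $w_l$ are analytic in $s\in\RR$. They form a set that is closed under conjugation, so $\gamma=\gamma_N(s)$ is real.

Put $z_l=e^{-\gamma}w_l$ and $y_l=1-1/w_l$. Exponentiating $N\Phi(w_l)$ gives $w_l^Ny_l^k=(-1)^{k-1}e^{Ns}$. The identity $\sum_l\Phi(w_l)=ks$ gives $\prod_ly_l=e^{N(s-\gamma)}$. Hence
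\begin{equation}\label{eq:bethe}
z_l^Ny_l^k=(-1)^{k-1}y_1\cdots y_k\qquad\text{for all }l .
\end{equation}

\paragraph{Step 2: the Perron eigenvalue.}
For $x\in\ZZ^k$ let $f(x)=\det\big(z_l^{x_i}y_l^{\,i}\big)_{i,l=1}^k$. Expanding the determinant shows that
\begin{equation}\label{eq:free}
\sum_i\big(e^\gamma f(x+e_i)-f(x)\big)=f(x)\sum_l(w_l-1).
\end{equation}
By \eqref{eq:bethe} and a cyclic permutation of the rows, $f(x_2,\dots,x_k,x_1+N)=f(x)$. So the restriction of $f$ to $x_1<\dots<x_k<x_1+N$ is a function on the configurations of the ring.

The $i$-th term on the left of \eqref{eq:free} is the determinant whose $i$-th row has been replaced by
\[
z_l^{x_i}y_l^{\,i}(w_l-1)=e^\gamma z_l^{x_i+1}y_l^{\,i+1}.
\]
If $x_{i+1}=x_i+1$, two rows are proportional and this term vanishes. By the cyclic symmetry, the $k$-th term vanishes if $x_1+N=x_k+1$. The blocked jumps therefore drop out of \eqref{eq:free}, and $\mathcal L_\gamma f=f\sum_l(w_l-1)$.

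As $s\to\infty$ we have $e^{-s}w_l\to e^{\ii\vartheta_l}$, so $z_l\to e^{\ii\vartheta_l}$ and $y_l\to1$. By Vandermonde's formula,
\[
(2\ii)^{-k(k-1)/2}f(x)\longrightarrow\prod_{i<i'}\sin\frac{\pi(x_{i'}-x_i)}N>0 .
\]
For large $s$, the function $f$ is thus not orthogonal to the positive left Perron eigenvector of $\mathcal L_\gamma$. It follows that
\begin{equation}\label{eq:perron}
\Lambda_{N,k}(\gamma_N(s))=\sum_l(w_l-1)
\end{equation}
for large $s$. The Perron eigenvalue is simple, hence real analytic in $\gamma$. So \eqref{eq:perron} holds for all $s\in\RR$.

\paragraph{Step 3: the limit $N\to\infty$.}
Let $s>s_c$. The closed segment $s+\ii[-\pi\rho,\pi\rho]$ lies in the domain of $W$, and the sums above are Riemann sums. The convex functions $N^{-1}\Lambda_{N,k}$ converge locally uniformly by Theorem \ref{thm:eig}. So \eqref{eq:perron} gives $\Lambda(\Gamma(s),\rho)=E(s)$, where
\[
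\Gamma(s)=\frac1{2\pi\rho}\int_{-\pi\rho}^{\pi\rho}\ln W(s+\ii\vartheta)\,d\vartheta,\qquad
E(s)=\frac1{2\pi}\int_{-\pi\rho}^{\pi\rho}\big(W(s+\ii\vartheta)-1\big)\,d\vartheta .
\]

The point $\zeta=W(s+\ii\pi\rho)$ lies in the upper half-plane. The condition $\im\Phi(\zeta)=\pi\rho$ says exactly that the triangle with vertices $0,1,\zeta$ has angles $\rho\varphi$ at $0$ and $(1-\rho)\varphi$ at $1$, for some $\varphi\in(0,\pi)$. This is a bijection between $s\in(s_c,\infty)$ and $\varphi\in(0,\pi)$. By the law of sines,
\[
\im\zeta=\varphi J(\varphi),\qquad
s=(1-\rho)\ln\frac{\sin((1-\rho)\varphi)}{\sin\varphi}+\rho\ln\frac{\sin(\rho\varphi)}{\sin\varphi},
\]
and $\zeta\to1-\rho$ as $\varphi\to0$. The substitution $w=W(s+\ii\vartheta)$ gives
\[
E=\frac1{2\pi\ii}\int_{\bar\zeta}^{\zeta}\Big(1-\frac{1-\rho}w\Big)dw=\frac\varphi\pi\big(J(\varphi)-\chi(\rho)\big),
\qquad
\Gamma=\frac1{2\pi\ii\rho}\int_{\bar\zeta}^{\zeta}\Phi'(w)\ln w\,dw .
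\]
The last integrand extends holomorphically to $\CC\setminus(-\infty,0]$. Hence $\Gamma\to0$ as $\varphi\to0$.

Differentiating the definitions of $E$ and $\Gamma$ in $s$ gives
\[
E'(s)=\frac{\im\zeta}\pi=\frac{\varphi J(\varphi)}\pi,\qquad\Gamma'(s)=\frac{\arg\zeta}{\pi\rho}=\frac\varphi\pi .
\]
Since $ds/d\varphi=\rho^2\cot(\rho\varphi)+(1-\rho)^2\cot((1-\rho)\varphi)-\cot\varphi$, integration yields
\[
\Gamma=\frac1\pi\Big(\mathsf B(\rho\varphi)+\mathsf B((1-\rho)\varphi)-\mathsf B(\varphi)\Big).
\]
The convex function $\Lambda(\cdot,\rho)$ has derivative $E'/\Gamma'=J(\varphi)$ at $\Gamma$. By Theorem \ref{thm:eig}, $L(J(\varphi),\rho)=\Gamma J(\varphi)-E$, which is \eqref{eq:Ltasep}. \qed

\subsection{Proof of Corollary \ref{cor:asep}}

\paragraph{Step 1: the zero set.}
The uniform measure on the ring is stationary, so $\Lambda_{N,k}'(0)=(p-q)k(N-k)/(N-1)$. By convexity, $\Lambda(\gamma,\rho)\ge\gamma(p-q)\chi(\rho)$ for all $\gamma$. Theorem \ref{thm:eig} gives $L((p-q)\chi(\rho),\rho)=0$. By Proposition \ref{prop:convex}, $L$ vanishes for $0\le j\le(p-q)\chi(\rho)$.

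Conversely, let $L(j,\rho)=0$. Take competitors with $n\to\infty$, $\delta\to0$ and cost $o(n^2)$. For each $\beta>0$ we have $|a-c|\le\beta+C_\beta\psi(a,c)$, so
\begin{equation}\label{eq:close}
\EE\sum_{x\in V_n}\sum_\sigma\int_0^n|a_\sigma(t,x)-c_\sigma(x,h_{t-})|\,dt=o(n^2).
\end{equation}
Let $\mu_n$ be the law of the particle configuration seen from a uniform point of $[0,n]\times V_n$. Any limit point $\mu$ is translation invariant and has density $\rho$.

Let $F$ be a local function of the particle configuration. Apply the compensation formula to the sum of those translates of $F$ that depend only on heights in $V_n$. By \eqref{eq:close}, this gives $n^2\mu_n(\mathcal LF)=o(n^2)$, where $\mathcal L$ is the generator of the ASEP. So $\mu(\mathcal LF)=0$ for all local $F$, and $\mu$ is stationary \cite[Proposition I.2.13]{Lig}. The same argument for $\sum_{x\in V_n}h_t(x)$ gives $j=\mu(c_+-c_-)$.

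The translation invariant stationary measures of the ASEP are the mixtures of Bernoulli product measures \cite[Theorem VIII.3.9(a)]{Lig}. Hence $j$ is an average of $(p-q)\chi(r)$ over densities $r$ with mean $\rho$. By concavity, $0\le j\le(p-q)\chi(\rho)$.

\paragraph{Step 2: the step initial state.}
For $b>0$ let $u(t,\xi)=(\xi+bt)^2/(4bt)$ if $|\xi|<bt$, and $u(t,\xi)=\xi\vee0$ otherwise. Then $\partial_tu=b\chi(\partial_\xi u)$ and $u(1,0)=b/4$. By \eqref{eq:Lup}, $I(u)<\infty$. By Step 1, $I(u)=0$ when $b=p-q$. So $\Psi$ is finite, and it vanishes for $\alpha\le(p-q)/4$.

The minimum in the definition of $\Psi$ is attained because $I$ has compact sublevel sets. If $I(u)=0$, then $\partial_tu\le(p-q)/4$ almost everywhere by Step 1. Hence $\Psi(\alpha)>0$ for $\alpha>(p-q)/4$.

Finally, $\Psi$ is convex because $I$ is, and therefore continuous. Theorem \ref{thm:ldp}, applied to the sets $\{u(1,0)\ge\alpha\}$ and $\{u(1,0)>\alpha\}$, gives the limit. \qed

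\section{Appendix}

\subsection{Proof of inequality \eqref{eq:three}}

We may assume that the right side is finite. The function $F(a)=a\ln(1+a)$ is increasing and convex. If $c\in\{0\}\cup[c_*,c^*]$ and $\psi(a,c)<\infty$, then $|\psi(a,c)-F(a)|\le C(1+a)$. Moreover
\[
F(a_1+a_2+a_3)\le\frac13\sum_iF(3a_i)\le\sum_i\big(F(a_i)+a_i\ln3\big).
\]
Hence $\psi(a,c)\le\sum_i\psi(a_i,c_i)+C(1+\sum_ia_i)$. Now apply \eqref{eq:young} with $\lambda=C/\theta$. \qed

\subsection{Proof of Lemma \ref{lem:var}}

1. The conditioned law is absolutely continuous with respect to $\PP$. By Girsanov's theorem for random measures \cite[Theorem III.3.17]{JS}, the moves have intensities $a=Yc$ under it, with $Y\ge0$ predictable.

Let $\phi_\sigma(t,x)$ be bounded, predictable and supported on finitely many sites of $V$. Let $n_{x,\sigma}$ count the moves $(x,\sigma)$. The random variable
\[
\exp\Big(\sum_{x,\sigma}\int_0^\tau\phi\,dn_{x,\sigma}-\sum_{x,\sigma}\int_0^\tau c\,(e^\phi-1)\,dt\Big)
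\]
has mean at most $1$ under $\PP$. Its conditional mean is thus at most $1/\PP(h\in A)$. By Jensen's inequality,
\[
\EE\Big[\sum_{x,\sigma}\int_0^\tau c\,\big(Y\phi-e^\phi+1\big)\,dt\ \Big|\ h\in A\Big]\le-\ln\PP(h\in A).
\]
Take for $\phi$ the truncation of $\ln Y$ to $[-l,l]$, on the sites with $|x|\le l$. The integrand is nonnegative and increases to $\psi(a,c)$ as $l\to\infty$. Monotone convergence gives the claim.

\smallskip
2. We may assume that the cost is finite. Let $\bar a$ and $\bar c$ be the total intensity and the total rate along $h'$. Let $T_1<T_2<\cdots$ be its jump times, with $T_0=0$. Let $a_l$ and $c_l$ be the intensity and the rate of the move made at $T_l$. Put
\[
Z=\exp\Big(\int_0^\tau(\bar a-\bar c)\,dt\Big)\prod_{l\ge1:\ T_l\le\tau}\frac{c_l}{a_l}.
\]
By \eqref{eq:young} and the compensation formula, $\ln Z$ is integrable with mean $-\eE(h';[0,\tau]\times V)$.

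For each $l$, the process $\exp(\int_{T_l}^t\bar a)\mathbf 1\{t<T_{l+1}\}$, $t\ge T_l$, is a nonnegative local martingale. Given the past at $T_l$, its mean is at most $1$. This has two consequences. With the weight $\exp(\int_{T_l}^{\tau}\bar a)$, the event of no further jump has conditional mass at most $1$. With the weight $\exp(\int_{T_l}^{T_{l+1}}\bar a)/a_{l+1}$, the conditional law of the time and type of the next jump is dominated by Lebesgue measure times counting measure.

The remaining factor of $Z$ is $\exp(-\int_0^\tau\bar c)\prod_lc_l$. This is the density of the path law of the chain with respect to the same reference measures. Conditioning successively, from the last jump to the first, gives $\EE[Z\mathbf 1_A(h')]\le\PP(h\in A)$. As $h'\in A$ almost surely, Jensen's inequality finishes the proof. \qed

\subsection{Proof of Lemma \ref{lem:mod}}

Apply \eqref{eq:avg} with $b=\beta/(2d)$ to $u_N(t,\cdot)-u_N(t',\cdot)$. On the event in question, a fixed set of $O(N^d)$ sites of $V$ makes at least $\beta'N^{d+1}$ moves during one of the intervals $[l\tau N,(l+2)\tau N]$, $0\le l\le T/\tau$. Here $\beta'>0$ does not depend on $\tau$.

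The number of these moves is dominated by a Poisson variable of mean $C\tau N^{d+1}$. For every $\lambda>0$ the probability is therefore at most
\[
(1+T/\tau)\exp\big(-N^{d+1}(\lambda\beta'-C\tau e^\lambda)\big).
\]
Take $\lambda=\ln(1/\tau)$. \qed

\subsection{Proof of Lemma \ref{lem:track}}

Write $G_l=G(l\tau,\cdot)$, so that $|G_{l+1}-G_l|\le\kappa$. Set $X^G_{l\tau}=\lfloor G_l\rfloor$. In the window $(l\tau,(l+1)\tau]$, each site with $\lfloor G_{l+1}(x)\rfloor\ne\lfloor G_l(x)\rfloor$ makes the one required move, at an independent uniform time. In the periodic case these times are repeated periodically.

At any time in the window, $X^G=\lfloor G'\rfloor$ for a function $G'$ with $G'(x)\in\{G_l(x),G_{l+1}(x)\}$. The increments of $G'$ lie in $[0,1]$, so $X^G\in\hH$. Also $|X^G-G|\le1+\kappa$. All moves are admissible, and they are upward in the one-sided case. Their rates are therefore at least $c_*$.

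In the natural filtration, a pending move has intensity $a=1/((l+1)\tau-t)$. With $U$ uniform on $(0,\tau)$, the compensation formula gives
\[
\EE\int\big(a\ln(a/c)-a\big)\,dt\le\EE\ln\frac1{c_*U}-1=\ln\frac1{c_*\tau}.
\]
Since $\psi(a,c)=a\ln(a/c)-a+c$, this is the stated bound. \qed

\subsection{Proof of Lemma \ref{lem:steer}}

Let $\rho=k/N$ on the torus and $\rho=\frac12$ on the interval, and put $\kappa=m(\rho)$. We have to add the cells $(x,l)$ with $x\in V$ and $f(x)<l\le f'(x)$. There are at most $3d\theta N|V|$ of them. Give the cell $(x,l)$ the rank $\lfloor(l-\rho\cdot x)/\kappa\rfloor$, which is compatible with periodicity. The ranks lie in a set of $\lceil C_1N\rceil$ consecutive integers, for a constant $C_1\ge1$.

Adding $(x,l)$ is an admissible move as soon as the cells $(x,l-1)$, $(x+e_i,l)$ and $(x-e_i,l-1)$, $i=1,\dots,d$, lie under the interface. These cells lie under $f'$ and have strictly smaller rank. So the cells can be added rank by rank, and in any order within a rank.

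Divide $[0,\theta N]$ into $\lceil C_1N\rceil$ windows of equal length $\tau\ge\theta/(2C_1)$, one for each rank. Suppose that a rank has $n$ cells and that all earlier ranks have been completed. Then exactly these $n$ moves occur in its window with probability at least $(c_*\tau)^ne^{-c^*|V|\tau}$. The product over all windows is at least
\[
e^{-c^*|V|\theta N}\Big(1\wedge\frac{c_*\theta}{2C_1}\Big)^{3d\theta N|V|}.
\]
Since $|V|=O(N^d)$, the lemma follows. \qed

\end{document}
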